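\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Ginv}{\mathscr{G}_{inv}}
\newcommand{\Ufin}{\mathscr{U}_{fin}}
\newcommand{\Fw}{(\mathrm{F}_{\omega})}
\newcommand{\tw}{\widetilde{\omega}}
\DeclareMathOperator{\Div}{Div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Floyd Boundaries and H\"older Cocycle Superrigidity]{Floyd Boundaries and H\"older Continuous Cocycle Superrigidity for Full Shifts}
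\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finitely generated infinite groups whose full shifts are H\"older continuous cocycle superrigid for all Polish targets with a bi-invariant metric. They are the groups whose Floyd boundary is a single point for every exponential scaling function. This extends a theorem of Chung and Jiang, who assumed one end, sub-exponential divergence and an undistorted element. It covers all groups without non-abelian free subgroups that are not virtually cyclic. It also disproves their conjecture that one end suffices, since no relatively hyperbolic group is superrigid in this sense. We give the corresponding criterion for general moduli of continuity and for subshifts with specification. Finally, we construct a group that has non-trivial Floyd boundary for an exponential scaling function and is not relatively hyperbolic. Thus relative hyperbolicity is not the only obstruction, and a question of Olshanskii, Osin and Sapir has a negative answer.
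\end{abstract}
\maketitle

\section{Introduction}
Popa's cocycle superrigidity theorem \cite{Popa} says that for many groups $G$, among them all infinite groups with property (T), every measurable cocycle over a Bernoulli shift of $G$ with target in $\Ufin$ is cohomologous to a homomorphism. Here $\Ufin$ consists of the Polish groups that embed as closed subgroups in the unitary group of a finite von Neumann algebra. For discrete targets the topological analogue is understood. By work of Chung and Jiang \cite{CJ1} and Cohen \cite{Cohen}, the full shifts of a finitely generated infinite group are superrigid for continuous cocycles into countable groups exactly when the group has one end.

For non-discrete targets one needs more than continuity, as in the work of Katok and Spatzier \cite{KS} on Anosov actions and of Schmidt \cite{Schmidt} on $\Z^d$-subshifts. Let $\Ginv\supset\Ufin$ be the class of Polish groups equipped with a compatible bi-invariant metric (see \cite{Furman}); such a metric is always complete. Chung and Jiang \cite{CJ2} studied the class
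\[
\begin{split}
\cG_H:=\{G\mid{}&\text{for all finite $A$ and all $H\in\Ginv$, each H\"older cocycle}\\
&\text{$G\times A^G\to H$ is H\"older cohomologous to a homomorphism}\}.
\end{split}
\]
They proved that a finitely generated group lies in $\cG_H$ if it has one end, sub-exponential divergence and an undistorted element. They conjectured that, for non-torsion groups, one end alone is enough. We know of no later progress on this problem.

We determine the finitely generated infinite groups in $\cG_H$, and we do so for each regularity separately. A \emph{modulus} is a non-increasing function $\omega:\{0,1,2,\dots\}\to(0,\infty)$ that tends to $0$ and satisfies $\omega(n)\le K\omega(n+1)$ for some constant $K$. A map on a subshift is \emph{$\omega$-continuous} if changing coordinates at distance at least $n$ from the identity moves its value by $O(\omega(n))$. H\"older continuity corresponds to $\omega(n)=r^n$ with $0<r<1$. We say that $G$ has \emph{property $\Fw$} if $\omega$ is summable and the Floyd boundary $\partial_\omega G$ is a single point (see Section \ref{sec:floyd}). For summable $\omega$ we put $\tw(n):=\sum_{k\ge n/2}\omega(k)$.

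\begin{thm}\label{thm:main}
Let $G$ be a finitely generated infinite group, $A$ a finite set, $X\subseteq A^G$ a subshift and $\omega$ a modulus.

(1) Suppose that $G$ has $\Fw$ and $X$ has $\omega$-specification (see Section \ref{sec:spec}). Then every $\omega$-continuous cocycle $G\times X\to H$ with $H\in\Ginv$ is cohomologous to a homomorphism via a continuous transfer map. If $X$ is the full shift, or more generally has a safe symbol, then $\omega$-specification is automatic and the transfer map can be taken $\tw$-continuous.

(2) Suppose that $G$ does not have $\Fw$ and that $X$ contains two distinct points differing in finitely many coordinates. Then some $\omega$-continuous cocycle with target $c_0(G)\rtimes G\in\Ginv$ is not cohomologous to a homomorphism via a continuous transfer map. If $X$ is the full shift with the uniform Bernoulli measure, there is not even a measurable transfer map.
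\end{thm}

We write $\partial_rG$ for the Floyd boundary with respect to $\omega(n)=r^n$. Throughout, relatively hyperbolic means hyperbolic relative to a finite, possibly empty, collection of proper subgroups.

\begin{cor}\label{cor:main}
A finitely generated infinite group $G$ belongs to $\cG_H$ if and only if $\partial_rG$ is a single point for every $0<r<1$. This condition is a quasi-isometry invariant. It holds in each of the following cases:
\begin{enumerate}
\item[(a)] $G$ has one end and its divergence satisfies $\liminf_n\frac1n\log\Div(n)=0$;
\item[(b)] $G$ has no non-abelian free subgroup and is not virtually cyclic;
\item[(c)] $G$ is thick in the sense of \cite{Lev}.
\end{enumerate}
It fails whenever $G$ is relatively hyperbolic.
\end{cor}

Case (a) removes the undistorted element from \cite[Corollary 1.2]{CJ2}, and Remark \ref{rem:CJ} recovers the subshift version \cite[Theorem 1.1]{CJ2}. The last assertion shows that every one-ended hyperbolic group is a counterexample to the conjecture. For surface groups the conjecture fails already with a target in $\Ufin$ (Example \ref{ex:surface}).

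One might now expect $\cG_H$ to consist of the groups that are not relatively hyperbolic. This would follow from a positive answer to a question of Olshanskii, Osin and Sapir \cite[Problem 7.11]{OOS} (see also \cite{DM} and \cite[Question 1]{Lev}): is every finitely generated group whose Floyd boundary has at least three points relatively hyperbolic? The answer is no.

\begin{thm}\label{thm:nrh}
There is a finitely generated one-ended group $\Gamma$ that is not relatively hyperbolic and for which $\partial_r\Gamma$ has at least three points for some $0<r<1$. The Floyd boundary for $\omega(n)=(1+n)^{-2}$ also has at least three points. In particular, $\Gamma\notin\cG_H$.
\end{thm}

The proof of Theorem \ref{thm:main}(1) uses holonomies on the homoclinic relation, following \cite{Schmidt,CJ1,CJ2}, and Cohen's idea \cite{Cohen} of replacing a cyclic subgroup by a bi-infinite geodesic. The new observation is that the approximate holonomies are Lipschitz functions for the Floyd metric, and that every real Lipschitz function occurs as a coordinate of one. Cocycles of $G$ in the regular representation were used earlier by Peterson and Sinclair \cite{PS} to produce non-trivial measurable cocycles over Bernoulli shifts. The finite subgroups of growing order in the proof of Theorem \ref{thm:nrh} are inspired by Dunwoody's inaccessible group \cite{Dun}.

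Section \ref{sec:prelim} collects facts on Floyd boundaries and relative hyperbolicity. Section \ref{sec:coc} sets up holonomies and specification. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:nrh} in Section \ref{sec:nrh}. Section \ref{sec:ex} gives examples and discusses targets in $\Ufin$.

\section{Preliminaries}\label{sec:prelim}
Let $G$ be an infinite group with a fixed finite symmetric generating set $S$. We write $|g|$ for the word length, $d_S(g,h)=|g^{-1}h|$ and $B(n)=\{g:|g|\le n\}$. The Cayley graph has edges $\{g,gs\}$ with $s\in S$, and $g\to\infty$ means $|g|\to\infty$.

\subsection{Floyd boundaries}\label{sec:floyd}
Given a modulus $\omega$, assign to the edge $\{g,gs\}$ the length $\omega(\min\{|g|,|gs|\})$, and let $\delta_\omega$ be the resulting path metric on $G$. A map $u$ from $G$ to a metric space is $\delta_\omega$-Lipschitz if and only if there is $C$ with
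\begin{equation}\label{eq:lip}
d(u(g),u(gs))\le C\omega(|g|)\qquad(g\in G,\ s\in S).
\end{equation}
Suppose that $\omega$ is summable. Every point is then within $\sum_{k\ge n}\omega(k)$ of $B(n)$, so the completion of $(G,\delta_\omega)$ is compact. The points of $G$ are isolated in it, and the complement $\partial_\omega G$ of $G$ is non-empty. This complement is the \emph{Floyd boundary} \cite{Floyd}.

\begin{lem}\label{lem:floyd}
The following are equivalent.
\begin{enumerate}
\item $G$ has $\Fw$.
\item $\delta_\omega(g,h)\to0$ as $g,h\to\infty$.
\item Every map from $G$ to a complete metric space satisfying \eqref{eq:lip} converges as $g\to\infty$.
\item Every $u:G\to\R$ satisfying \eqref{eq:lip} has a finite limit as $g\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Compactness gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3)$\Rightarrow$(4) is clear. Assume (4). The function $u(g)=\sum_{k<|g|}\omega(k)$ shows that $\omega$ is summable. If $\partial_\omega G$ contained distinct points $\zeta,\zeta'$, then $u=\delta_\omega(\cdot,\zeta)$ would have no limit.
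\end{proof}

Let $\Div$ be the divergence function, normalized as in \cite{CJ2}. We only use that two elements of length $n$ are joined by a path of length at most $\Div(2n)$ avoiding the ball of radius $n/2-2$ about $e$. The next proposition gathers known criteria; for (2), compare \cite[Section 2]{Lev}.

\begin{proposition}\label{prop:trivial}
The group $G$ has $\Fw$ in each of the following cases.
\begin{enumerate}
\item $G$ has one end and $\sum_{g\in G}\omega(|g|)<\infty$.
\item $G$ has one end, $\liminf_n\frac1n\log\Div(n)=0$ and $\omega(n)=r^n$.
\item $G$ has no non-abelian free subgroup, $G$ is not virtually cyclic and $\omega$ is summable.
\item $G$ is thick and $\omega$ is summable.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Given $n$, any two sufficiently long elements are joined by a simple path outside $B(n)$. Its $\delta_\omega$-length is at most $2\sum_{|g|>n}\omega(|g|)$.

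(2) Let $|g|,|h|\ge n$. Move $g$ and $h$ along geodesics towards $e$ until they have length $n$, and then join them by a path as above. This gives
\[
\delta_\omega(g,h)\le \frac{2r^n}{1-r}+\Div(2n)\,r^{n/2-3}.
\]
Since $\Div$ is non-decreasing, the right side tends to $0$ along a subsequence.

(3) By Karlsson's theorem \cite{Kar}, a group whose Floyd boundary has at least three points contains a non-abelian free subgroup. Suppose that $\partial_\omega G$ consists of two points $\zeta,\zeta'$. The set of elements closer to $\zeta$ than to $\zeta'$ is infinite, has infinite complement, and is left by only finitely many edges. So $G$ has more than one end. By Stallings' theorem, $G$ is then virtually cyclic or contains a non-abelian free subgroup.

(4) This is the main theorem of \cite{Lev}.
\end{proof}

\subsection{Relatively hyperbolic groups}\label{sec:rh}
We use Bowditch's definition \cite{Bow}; see \cite{Hru} for its equivalence with the others. A graph is \emph{fine} if each edge lies on only finitely many circuits of each length. The group $G$ is \emph{relatively hyperbolic} if it acts on a connected, fine, hyperbolic graph $\mathcal K$ with finite edge stabilizers, finitely many orbits of edges, and no vertex fixed by all of $G$. The infinite vertex stabilizers are the conjugates of the peripheral subgroups. We quote two results about such groups.
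\begin{enumerate}
\item[(R1)] For some $0<r<1$, the Floyd boundary $\partial_rG$ maps onto the Bowditch boundary, and so has at least two points (Gerasimov \cite{Ger}).
\item[(R2)] An element of infinite order that fixes no vertex of $\mathcal K$ has virtually cyclic centralizer (Osin \cite[Theorem 4.3]{Osin}).
\end{enumerate}
The following fact is also standard.

\begin{lem}\label{lem:pairs}
The subgroups of $G$ that fix two distinct vertices of $\mathcal K$ are finite of uniformly bounded order.
\end{lem}
\begin{proof}
By hyperbolicity there is an integer $D$ such that any two geodesics with the same initial and terminal vertices are at distance less than $D$ at all times. Take two geodesics from $v$ to $w$ with different first edges. Follow both for time $\min\{D,d(v,w)\}$ and join the points reached by a geodesic. This last geodesic misses $v$, so the two first edges lie on a common circuit of length at most $3D$. Since $\mathcal K$ is fine and has finitely many orbits of edges, the number of first edges of geodesics from $v$ to $w$ is bounded independently of $v,w$. A group fixing $v$ and $w$ permutes these edges, and edge stabilizers have bounded order.
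\end{proof}

\section{Cocycles, holonomies and specification}\label{sec:coc}
\subsection{Cocycles and holonomies}
The shift action is $(gx)_h=x_{g^{-1}h}$. For $x,y$ in a subshift $X$, let $D(x,y)=\{h\in G:x_h\ne y_h\}$. The \emph{homoclinic relation} $\Delta_X$ consists of the pairs for which $D(x,y)$ is finite. We put $d_S(g,\emptyset)=\infty$ and $\omega(\infty)=0$.

Let $(H,d)\in\Ginv$. A map $f:X\to H$ is $\omega$-continuous if there is $C$ such that $d(f(x),f(y))\le C\omega(d_S(e,D(x,y)))$ for all $x,y$. A \emph{cocycle} is a map $c:G\times X\to H$ with $c(gh,x)=c(g,hx)c(h,x)$. It is $\omega$-continuous if every $c(g,\cdot)$ is. By bi-invariance and the inequality $\omega(n)\le K\omega(n+1)$, it suffices to check this for $g\in S$. In particular, a H\"older cocycle is $r^n$-continuous for a single $r<1$. The cocycle $c$ is \emph{cohomologous to a homomorphism} $\phi:G\to H$ \emph{via the transfer map} $b:X\to H$ if
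\begin{equation}\label{eq:cob}
c(g,x)=b(gx)\phi(g)b(x)^{-1}.
\end{equation}

For an $\omega$-continuous cocycle $c$ we define the \emph{approximate holonomies}
\[
\beta_g(x,y):=c(g^{-1},x)^{-1}c(g^{-1},y).
\]

\begin{lem}\label{lem:hol}
We have $\beta_e(x,y)=e_H$, and there is $C$ such that for all $x,y,z\in X$, $g,h\in G$ and $s\in S$,
\begin{align}
\beta_g(x,y)\beta_g(y,z)&=\beta_g(x,z),\label{eq:mult}\\
\beta_{hg}(hx,hy)&=c(h,x)\beta_g(x,y)c(h,y)^{-1},\label{eq:equiv}\\
d(\beta_g(x,y),\beta_{gs}(x,y))&\le C\omega\big(d_S(g,D(x,y))\big).\label{eq:step}
\end{align}
\end{lem}
\begin{proof}
The first assertion and \eqref{eq:mult} are immediate. Formula \eqref{eq:equiv} follows from $c(g^{-1}h^{-1},hx)=c(g^{-1},x)c(h,x)^{-1}$. Since $c((gs)^{-1},x)=c(s^{-1},g^{-1}x)c(g^{-1},x)$ and $d$ is bi-invariant, the left side of \eqref{eq:step} equals $d(c(s^{-1},g^{-1}x),c(s^{-1},g^{-1}y))$. Now use $D(g^{-1}x,g^{-1}y)=g^{-1}D(x,y)$.
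\end{proof}

For measurable statements we identify $A$ with $\Z/|A|\Z$. Then $A^G$ is a compact group on which $G$ acts by automorphisms, and the uniform Bernoulli measure is its Haar measure. By Lusin's theorem, for every measurable $b:A^G\to H$ the map $\tau\mapsto b(\cdot+\tau)$ is continuous for convergence in measure.

\begin{lem}\label{lem:conv}
(1) Suppose that $b$ is continuous and \eqref{eq:cob} holds for all $g$ in an infinite subgroup $\Lambda$. Then for $(x,y)\in\Delta_X$ we have $\beta_g(x,y)\to b(x)b(y)^{-1}$ as $g\to\infty$ in $\Lambda$.

(2) Suppose that $X=A^G$, $b$ is measurable and \eqref{eq:cob} holds almost everywhere for all $g\in G$. Then for finitely supported $\tau\in A^G$ we have $\beta_g(x,x+\tau)\to b(x)b(x+\tau)^{-1}$ in measure as $g\to\infty$.
\end{lem}
\begin{proof}
From \eqref{eq:cob} and bi-invariance,
\[
d\big(\beta_g(x,y),b(x)b(y)^{-1}\big)=d\big(b(g^{-1}x),b(g^{-1}y)\big).
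\]
Thus (1) follows from the uniform continuity of $b$. For $y=x+\tau$, the right side has the same distribution as $d(b(x),b(x+g^{-1}\tau))$. Since $g^{-1}\tau\to0$, this proves (2).
\end{proof}

\subsection{Specification}\label{sec:spec}
A \emph{ray} is an edge path $\gamma_0=e,\gamma_1,\gamma_2,\dots$ in the Cayley graph with $\gamma_i\to\infty$. For $(x,y)\in\Delta_X$ put
\[
\kappa_0(x,y):=\inf_{\text{rays }\gamma}\ \sum_{i\ge0}\omega\big(d_S(\gamma_i,D(x,y))\big).
\]
Let $\kappa(x,y)$ be the infimum of $\sum_{j=1}^m\kappa_0(x^{(j-1)},x^{(j)})$ over all finite chains $x=x^{(0)},\dots,x^{(m)}=y$ in the homoclinic class of $x$ in $X$.

\begin{definition}\label{def:spec}
The subshift $X$ has \emph{$\omega$-specification} if it has a dense homoclinic class $Y$ such that the subgroup $\{g\in G:gY=Y\}$ is infinite and
\[
\varepsilon(n):=\sup\{\kappa(x,y):x,y\in Y,\ d_S(e,D(x,y))\ge n\}\longrightarrow0 .
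\]
\end{definition}

\begin{lem}\label{lem:halves}
There are a partition $G=G^+\sqcup G^-$ and rays $\gamma^+,\gamma^-$ such that for every summable modulus $\omega$, every $n\geq 0$ and every $D\subseteq\{h\in G^\pm:|h|\ge n\}$,
\[
\sum_{i\ge0}\omega(d_S(\gamma^\pm_i,D))\le2\tw(n).
\]
\end{lem}
\begin{proof}
Since $G$ is infinite and finitely generated, there is a bi-infinite geodesic $(\gamma_i)_{i\in\Z}$ with $\gamma_0=e$. Put $\gamma_i^\pm=\gamma_{\pm i}$, and let $G^+$ be the set of $h$ with $d_S(h,\gamma_i)\ge i$ for all $i\ge0$. If $h\notin G^+$, then $d_S(h,\gamma_j)<j$ for some $j>0$, and so $d_S(h,\gamma_{-i})\ge i+j-d_S(h,\gamma_j)>i$ for all $i\geq0$. For $D$ as in the statement we get $d_S(\gamma_i^\pm,D)\ge\max\{i,n-i\}$. This maximum is at least $n/2$ and takes each value at most twice.
\end{proof}

A symbol $0\in A$ is \emph{safe} for a non-empty subshift $X$ if changing any coordinates of a point of $X$ to $0$ gives a point of $X$. Full shifts and the generalized golden mean subshifts of \cite{CJ2} have a safe symbol.

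\begin{lem}\label{lem:safe}
If $X$ has a safe symbol and $\omega$ is summable, then $X$ has $\omega$-specification with $\varepsilon(n)\le8\tw(n)$.
\end{lem}
\begin{proof}
The finitely supported points of $X$ form a dense $G$-invariant homoclinic class $Y$. Let $x,y\in Y$ with $d_S(e,D(x,y))\ge n$. Set the coordinates $x_h$ with $|h|\ge n$ to $0$, first for $h\in G^+$ and then for $h\in G^-$. The same two steps applied to $y$ lead to the same point. So $x$ and $y$ are joined by a chain of four steps, each with $\kappa_0\le2\tw(n)$ by Lemma \ref{lem:halves}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $(x,y)\in\Delta_X$, say $D(x,y)\subseteq B(R)$. The right side of \eqref{eq:step} is then at most $CK^R\omega(|g|)$. By Lemma \ref{lem:floyd}, the limit
\[
\beta(x,y):=\lim_{g\to\infty}\beta_g(x,y)
\]
exists. By \eqref{eq:mult} and \eqref{eq:equiv}, for mutually homoclinic $x,y,z$ and all $h\in G$,
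\begin{equation}\label{eq:beta}
\beta(x,y)\beta(y,z)=\beta(x,z),\qquad \beta(hx,hy)=c(h,x)\beta(x,y)c(h,y)^{-1}.
\end{equation}
Summing \eqref{eq:step} along a ray gives $d(\beta(x,y),e_H)\le C\kappa_0(x,y)$. The first identity in \eqref{eq:beta} improves this to $d(\beta(x,y),e_H)\le C\kappa(x,y)$.

Take $Y$ as in Definition \ref{def:spec}, let $\Lambda=\{g:gY=Y\}$, and fix $\bar x\in Y$. Put $b(x)=\beta(x,\bar x)$ for $x\in Y$. For $x,y\in Y$ we have
\begin{equation}\label{eq:betab}
\beta(x,y)=b(x)b(y)^{-1},
\end{equation}
and therefore
\begin{equation}\label{eq:modb}
d(b(x),b(y))\le C\varepsilon(n)\quad\text{whenever } d_S(e,D(x,y))\ge n.
\end{equation}
As $Y$ is dense and $H$ is complete, $b$ extends to a continuous map on $X$ that still satisfies \eqref{eq:modb}.

Consider the continuous cocycle $c'(h,x)=b(hx)^{-1}c(h,x)b(x)$. By the second identity in \eqref{eq:beta}, we have $c'(h,x)=c'(h,y)$ whenever \eqref{eq:betab} holds for both $(x,y)$ and $(hx,hy)$. For $h\in\Lambda$ it follows that $c'(h,\cdot)$ is constant on $Y$, hence on $X$. So \eqref{eq:cob} holds on the infinite group $\Lambda$, and Lemma \ref{lem:conv}(1) shows that \eqref{eq:betab} holds for \emph{all} $(x,y)\in\Delta_X$. Now the same argument shows that $c'(h,\cdot)$ is constant for every $h\in G$. Thus $c'$ is a homomorphism.

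The assertion about safe symbols follows from Lemma \ref{lem:safe} and \eqref{eq:modb}.
\end{proof}

For the converse, let $V$ be the real Banach space $c_0(G)$ or $\ell^2(G)$, with the action $(gv)(h)=v(g^{-1}h)$. On $V\rtimes G$, with product $(v,g)(w,k)=(v+gw,gk)$, put
\[
d((v,g),(w,k))=\begin{cases}\min\{1,\|v-w\|\}&\text{if }g=k,\\ 1&\text{if }g\ne k.\end{cases}
\]
This metric is complete and separable. It is bi-invariant because $G$ acts by linear isometries. Hence $V\rtimes G\in\Ginv$.

Given $u:G\to\R$, define functions $\eta(g)$ on $G$ by
\[
\eta(g)(h):=u(h^{-1}g)-u(h^{-1}).
\]
Then $\eta(gk)=\eta(g)+g\eta(k)$. Fix a symbol $1\in A$, and let $\chi(x)$ be the indicator function of $\{h:x_h=1\}$, so that $\chi(gx)=g\chi(x)$.

\begin{lem}\label{lem:example}
Suppose that $\eta(s)\in V$ for all $s\in S$, and that $u$ has no finite limit at infinity. Then
\[
c_u(g,x):=\big(\chi(gx)\,\eta(g),\,g\big),
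\]
where the product of functions is pointwise, is a continuous cocycle with values in $V\rtimes G$. If some $(x,y)\in\Delta_X$ has $x_e=1\ne y_e$, then $c_u$ is not cohomologous to a homomorphism via a continuous map. If $X=A^G$ and $|A|\ge2$, it is not so via a measurable map either.
\end{lem}
\begin{proof}
Every $\eta(g)$ lies in $V$, so $c_u$ is well defined and continuous. It is a cocycle because
\[
c_u(g,kx)c_u(k,x)=\big(\chi(gkx)(\eta(g)+g\eta(k)),\,gk\big)=c_u(gk,x).
\]
Using $g\eta(g^{-1})=-\eta(g)$ we compute $\beta_g(x,y)=\big((\chi(x)-\chi(y))\eta(g),\,e\big)$. Since $\eta(g)(e)=u(g)-u(e)$, it follows that
\[
d(\beta_g(x,y),\beta_{g'}(x,y))\ge\min\{1,|u(g)-u(g')|\}\qquad\text{if }x_e=1\ne y_e.
\]
So for such pairs $\beta_g(x,y)$ does not converge as $g\to\infty$, and Lemma \ref{lem:conv}(1) rules out a continuous transfer map. On the full shift, let $\tau\ne0$ be supported at $e$. The inequality holds with $y=x+\tau$ on the set $\{x_e=1\}$, which has positive measure. So $\beta_g(x,x+\tau)$ is not Cauchy in measure, and Lemma \ref{lem:conv}(2) applies.
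\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By Lemma \ref{lem:floyd}, some $u:G\to\R$ satisfies \eqref{eq:lip} and has no finite limit. Then $|\eta(s)(h)|\le C\omega(|h|)$ for $s\in S$, so $\eta(s)\in c_0(G)$. If $d_S(e,D(x,y))=n$, then $\chi(sx)$ and $\chi(sy)$ differ only at elements of length at least $n-1$. Hence $d(c_u(s,x),c_u(s,y))\le CK\omega(n)$, and $c_u$ is $\omega$-continuous. After translating the given homoclinic pair and renaming the symbols, we may assume $x_e=1\ne y_e$. Now apply Lemma \ref{lem:example}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $\omega(n)=r^n$ we have $\tw(n)\le r^{n/2}/(1-r)$, so the equivalence follows from Theorem \ref{thm:main}. By Lemma \ref{lem:floyd}, the condition says that every $u:G\to\R$ whose increments along edges decay exponentially has a limit at infinity. If $f:G'\to G$ is a quasi-isometry, the increments of $u\circ f$ also decay exponentially. If $u\circ f$ has a limit then so does $u$, because $f(G')$ is coarsely dense. This proves the invariance. The remaining assertions follow from Proposition \ref{prop:trivial} and (R1).
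\end{proof}

\section{Proof of Theorem \ref{thm:nrh}}\label{sec:nrh}
The group $\Gamma$ will be generated by a subgroup $P$ and one more element. Its relations force every relatively hyperbolic structure to be trivial. On the other hand, they fit together in a tree-like pattern, which lets us construct a non-constant function on $\Gamma/P$ recursively. Exponentially distorted elements of $P$ make the increments of this function decay exponentially.

\subsection{The group}
Let $L$ be the group with generators $a_k$ $(k\ge0)$ and $p_k,q_k$ $(k\ge1)$ and relations
\[
p_k^2=q_k^2=[a_k,p_k]=1\quad(k\geq1),\qquad [q_j,a_k]=[q_j,p_k]=[q_j,q_k]=1\quad(1\le j<k).
\]
Put $E_0=F_0=\{e\}$ and, for $k\ge1$,
\[
E_k=\langle q_1,\dots,q_{k-1},p_k\rangle,\qquad F_k=\langle q_1,\dots,q_k\rangle.
\]
The abelianization shows that $E_k\cong F_k\cong(\Z/2\Z)^k$ and $\langle E_k,a_k\rangle=E_k\times\langle a_k\rangle$, with $a_k$ of infinite order. Note that $F_k\subseteq E_{k+1}\cap F_{k+1}$. Let $\theta_k:E_k\to F_k$ be the isomorphism that fixes $q_1,\dots,q_{k-1}$ and sends $p_k$ to $q_k$.

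\begin{lem}\label{lem:P}
There is a finitely generated group $P\supseteq L$ with the following properties.
\begin{enumerate}
\item $P$ has a central element of infinite order and is not virtually cyclic.
\item In $P$, the elements of $E_k$ have length $O(k^2)$, and $a_k^i$ has length $O(1+k+\log|i|)$ for $i\ne0$. The implied constants do not depend on $k$ or $i$.
\item The following graph $\cL$ is a forest. Its vertex set is $\bigsqcup_{k\geq0}(P/E_k\sqcup P/F_k)$. Each coset $hE_k$ contributes an edge from $hE_k$ to $ha_kE_k$. Each coset $hF_k$ contributes an edge from $hF_k$ to $hE_{k+1}$ and an edge from $hF_k$ to $hF_{k+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L'$ be the multiple HNN extension of $L$ with stable letters $z_k$ $(k\geq 0)$ and relations $z_0a_0z_0^{-1}=a_0^2$ and $z_ka_0z_k^{-1}=a_k$ for $k\ge1$. List the generators $a_k,p_k,q_k,z_k$ as $x_1,x_2,\dots$ in order of increasing $k$. We embed $L'$ by the method of Higman, Neumann and Neumann \cite{HNN}. In the free product of $L'$ with the free group on $y_1,y_2$, the elements $w_n=y_1^ny_2y_1^{-n}$ are a basis of a free subgroup. So are the elements $x_nw_n$, as one sees by killing $L'$. Let $P_0$ be the HNN extension with relations $y_3w_ny_3^{-1}=x_nw_n$. It is generated by $y_1,y_2,y_3$, and $x_n$ has length at most $4n+4$. Put $P=P_0\times\Z$. Then (1) holds. Binary expansion gives $|a_0^i|=O(1+\log|i|)$, and (2) follows from $a_k^i=z_ka_0^iz_k^{-1}$ for $k\geq1$.

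The presentation of $L$ is that of the fundamental group of the following graph of groups. The vertex groups are the $E_k$ and the $F_k$. There is a loop at $E_k$ with edge group $E_k$ and stable letter $a_k$. The vertex $F_k$ is joined to $E_{k+1}$ and to $F_{k+1}$ by edges with group $F_k$. One further edge joins $E_0$ to $F_0$. All edge maps are inclusions. The graph $\cL$ is a disjoint union, indexed by $P/L$, of copies of a subgraph of the Bass--Serre tree \cite{Serre}. This proves (3).
\end{proof}

Define
\begin{equation}\label{eq:Gamma}
\Gamma:=\big\langle P,t_0,t_1,\dots\ \big|\ t_k^{-1}gt_k=\theta_k(g)\ \ (g\in E_k),\quad t_k^{-1}a_kt_k=t_{k+1}\quad(k\ge0)\big\rangle.
\end{equation}
A finite symmetric generating set of $P$, together with $t_0^{\pm1}$, generates $\Gamma$. From now on lengths refer to this set. Since $|t_{k+1}|\le2|t_k|+O(k+1)$, we have $|t_k|=O(2^k)$. With $J_k:=2^{2^k}$, Lemma \ref{lem:P}(2) therefore gives
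\begin{equation}\label{eq:lengths}
|g|=O(2^k)\qquad\text{for all } g\in E_k\cup\{t_k\}\cup\{a_k^i:|i|\le J_k\}.
\end{equation}

\begin{lem}\label{lem:embed}
The natural map $P\to\Gamma$ is injective.
\end{lem}
\begin{proof}
The group $\Gamma$ is the direct limit of the groups $\Gamma_n$ obtained by keeping only $P,t_0,\dots,t_n$ and the relations in \eqref{eq:Gamma} among them. It suffices to show that $\Gamma_n$ is an iterated HNN extension of $P$. We adjoin the letters in the order $t_n,t_{n-1},\dots,t_0$. The first extension is along $\theta_n$. Suppose that $t_{k+1}$ has been adjoined. It has infinite order, and it centralizes $F_k$ because $\theta_{k+1}$ is the identity on $F_k$. So $\theta_k$ extends to an isomorphism $E_k\times\langle a_k\rangle\to F_k\times\langle t_{k+1}\rangle$ with $a_k\mapsto t_{k+1}$. We adjoin $t_k$ along this isomorphism.
\end{proof}

\begin{lem}\label{lem:nrh}
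The group $\Gamma$ is not relatively hyperbolic, and it has one end.
\end{lem}
\begin{proof}
Suppose that $\Gamma$ acts on a graph $\mathcal K$ as in Section \ref{sec:rh}. By Lemma \ref{lem:pairs}, an element of infinite order fixes at most one vertex. By (R2), the central element of $P$ in Lemma \ref{lem:P}(1) fixes a vertex $v$. As $v$ is unique, $P$ fixes $v$. The group $E_k=t_kF_kt_k^{-1}$ has order $2^k$ and fixes both $v$ and $t_kv$. Hence $t_kv=v$ for large $k$, by Lemma \ref{lem:pairs}. If $t_{k+1}v=v$, then $a_k=t_kt_{k+1}t_k^{-1}$ fixes both $v$ and $t_kv$, so $t_kv=v$. By descending induction $t_0v=v$. Thus $\Gamma$ fixes $v$, a contradiction.

If $\Gamma$ had more than one end, it would split over a finite subgroup by Stallings' theorem, and the Bass--Serre tree would be such a graph $\mathcal K$.
\end{proof}

\subsection{A complex of triangles}
We define a $2$-complex $Z$ on which $\Gamma$ acts. Its vertex set is $\Gamma/P$. For each $k\ge0$ and each coset $gE_k\in\Gamma/E_k$ it has
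\begin{itemize}
\item an oriented edge $[g]_k$ from $gP$ to $gt_kP$;
\item a triangle with \emph{apex} $gP$, \emph{spokes} $[g]_k$ and $[ga_k]_k$, and \emph{base} $[gt_k]_{k+1}$.
\end{itemize}
These cells have \emph{level} $k$. They are well defined because $a_k$ centralizes $E_k$ and $t_k^{-1}E_kt_k=F_k\subseteq E_{k+1}$. The triangle closes up because $t_kt_{k+1}=a_kt_k$. A real function $\xi$ on the edges is \emph{closed} if for every triangle
\begin{equation}\label{eq:closed}
\xi([gt_k]_{k+1})=\xi([ga_k]_k)-\xi([g]_k).
\end{equation}

\begin{lem}\label{lem:exact}
If $\xi$ is closed, there is $u:\Gamma\to\R$, constant on each coset $gP$, with $u(e)=0$ and $u(gt_k)-u(g)=\xi([g]_k)$ for all $g$ and $k$. In particular, $H^1(Z;\R)=0$.
\end{lem}
\begin{proof}
In the Cayley graph of $\Gamma$ for the generators $P\sqcup\{t_0,t_1,\dots\}$, give the $t_k$-edge starting at $g$ the value $\xi([g]_k)$, and give all $P$-edges the value $0$. The signed sum around each defining relation vanishes. This is clear for the relations of $P$. For the two families in \eqref{eq:Gamma}, it follows respectively from the fact that $[g]_k$ depends only on $gE_k$, and from \eqref{eq:closed}. So we may define $u$ by summing along paths from $e$.
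\end{proof}

Each coset $g\langle E_k,a_k\rangle$ defines a \emph{fan} of level $k$. It consists of the spokes $\sigma_i=[ga_k^i]_k$, $i\in\Z$, and of the triangles with spokes $\sigma_i,\sigma_{i+1}$. The numbering of the spokes is determined up to a shift. Each triangle belongs to exactly one fan, and each edge is a spoke of exactly one fan. Let $\cT$ be the graph whose vertices are the fans and whose edges are the triangles: a triangle of level $k$ joins its own fan to the fan of level $k+1$ that has its base as a spoke.

\begin{lem}\label{lem:forest}
The graph $\cT$ is a forest.
\end{lem}
\begin{proof}
We first identify the link of the vertex $P$ in $Z$. If $g\in P$, label the initial end of $[g]_k$ by $gE_k\in P/E_k$. If $gt_k\in P$, label the terminal end of $[g]_k$ by $gt_kF_k\in P/F_k$. This identifies the vertices of the link with those of $\cL$. The triangle indexed by $gE_k$ has a corner at $P$ in three situations.
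\begin{itemize}
\item If $h=g\in P$, the corner joins $hE_k$ to $ha_kE_k$.
\item If $h=gt_k\in P$, the corner joins $hF_k$ to $hE_{k+1}$.
\item If $h=ga_kt_k=gt_kt_{k+1}\in P$, the corner joins $hF_k$ to $hF_{k+1}$.
\end{itemize}
Corners of the first kind correspond bijectively to the cosets $hE_k$, and corners of each of the other kinds to the cosets $hF_k$. So the link is $\cL$, and all links in $Z$ are forests by Lemma \ref{lem:P}(3).

Let $Z'$ be obtained from $Z$ by removing small open cone neighbourhoods of the vertices. Then $Z$ is the union of $Z'$ and the closed cones, and these meet in the disjoint union of the links. By the Mayer--Vietoris sequence and Lemma \ref{lem:exact}, $H^1(Z';\R)=0$. The space $Z'$ deformation retracts to the graph $I$ that joins the centre of each triangle to the midpoints of its three sides. Hence $I$ is a forest. The spokes and triangles of a fan form a bi-infinite line in $I$. These lines are disjoint, and collapsing each of them to a point gives $\cT$.
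\end{proof}

\subsection{A function with exponentially small increments}
\begin{lem}\label{lem:xi}
There are a closed function $\xi$ and a number $0<r<1$ such that $\xi([e]_0)=1$, $\xi([a_0]_0)=\frac12$, and $|\xi([g]_0)|\le2r^{|g|}$ for all $g\in\Gamma$.
\end{lem}
\begin{proof}
Put $\psi_k(i)=\max\{0,1-|i|/J_k\}$. Take the fan with spokes $\sigma_i=[a_0^i]_0$ as the root of its component in $\cT$, and put $\xi=0$ on the spokes of fans in any other component. Moving away from the root, we give each fan a numbering of its spokes and a \emph{weight} $v\in\R$, and we define $\xi$ on its spokes. The root has weight $1$ and $\xi(\sigma_i)=\psi_0(i)$. As $J_0=2$, this gives the two prescribed values.

Let $\Phi$ be a fan of level $k$ whose parent has been treated, and let $T$ be the triangle joining them in $\cT$.
\begin{itemize}
\item \emph{Step up: the parent has level $k-1$.} Number the spokes of $\Phi$ so that $\sigma_0$ is the base of $T$. Let $v$ be the value of $\xi(\sigma_0)$ required by \eqref{eq:closed} for $T$. Put $\xi(\sigma_i)=v\psi_k(i)$ for all $i$.
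\item \emph{Step down: the parent has level $k+1$.} The base of $T$ is a spoke of the parent; let $v$ be the value of $\xi$ on it. Number the spokes of $\Phi$ so that $T$ has spokes $\sigma_{-1},\sigma_0$. Put $\xi(\sigma_i)=v\psi_k(i)$ for $i\ge0$ and $\xi(\sigma_i)=0$ for $i<0$.
\end{itemize}
In both cases \eqref{eq:closed} holds for $T$. By Lemma \ref{lem:forest}, each fan of the root component is treated once, and each of its triangles occurs as $T$. So $\xi$ is well defined and closed.

On a fan of level $k$ and weight $v$ we have $|\xi(\sigma_i)|\le|v|$ for all $i$, and $\xi(\sigma_i)=0$ for $|i|\ge J_k$. Moreover $|\xi(\sigma_{i+1})-\xi(\sigma_i)|\le|v|/J_k$, except possibly across the triangle leading to the parent. Consequently:
\begin{enumerate}
\item[(i)] A step up from level $k$ multiplies the absolute value of the weight by at most $1/J_k$. A step down does not increase it.
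\end{enumerate}

For an edge $\sigma=[g]_k$, let $\|\sigma\|$ be the least length of an element of $gE_k$. By \eqref{eq:lengths}, the values of $\|\cdot\|$ on the three sides of a triangle of level $k$ differ by $O(2^k)$. Also, in a fan of level $k$ we have $\|\sigma_i\|\le\|\sigma_0\|+O(2^k)$ for $|i|\le J_k$. If a fan has non-zero weight, then one side of the triangle $T$ is its own spoke $\sigma_0$, and another side is a spoke of the parent on which $\xi\neq0$. Hence there is a constant $M\ge|a_0|$ such that:
\begin{enumerate}
\item[(ii)] A step between levels $k$ and $k+1$, in either direction, that ends at a fan of non-zero weight increases $\|\sigma_0\|$ by at most $M2^k$.
\end{enumerate}

Now suppose that $\xi([g]_0)\ne0$. Consider the path in $\cT$ from the root to the fan with spoke $[g]_0$. By (i), all weights along it are non-zero. The path starts and ends at level $0$, so the number $m_k$ of its steps from level $k$ to level $k+1$ equals the number of its steps from level $k+1$ to level $k$. Put $N=\sum_km_k2^k$. By (i),
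\[
|\xi([g]_0)|\le\prod_kJ_k^{-m_k}=2^{-N}.
\]
In the last fan, $[g]_0=\sigma_i$ with $|i|\le1$. Since $E_0$ is trivial, (ii) gives
\[
|g|=\|[g]_0\|\le2MN+M.
\]
The lemma follows with $r=2^{-1/(2M)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nrh}]
By Lemma \ref{lem:nrh}, $\Gamma$ is one-ended and not relatively hyperbolic. Apply Lemma \ref{lem:exact} to the function $\xi$ of Lemma \ref{lem:xi}. The resulting function $u$ is constant along edges labelled by generators of $P$, and $|u(gt_0)-u(g)|\le2r^{|g|}$. So $u$ satisfies \eqref{eq:lip} for $\omega(n)=r^n$, and hence also for $\omega(n)=(1+n)^{-2}$. In either case it extends continuously to the compact completion. It equals $0$, $1$ and $\frac12$ on the infinite sets $P$, $t_0P$ and $a_0t_0P$ respectively. Therefore it takes these three values on $\partial_\omega\Gamma$. Finally, $\Gamma\notin\cG_H$ by Corollary \ref{cor:main}.
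\end{proof}

\section{Examples and remarks}\label{sec:ex}
\begin{example}
By Corollary \ref{cor:main}(b), the class $\cG_H$ contains all finitely generated infinite torsion groups. None of these is covered by \cite{CJ2}. It also contains all finitely generated amenable groups that are not virtually cyclic. For all these groups, and for thick groups, Theorem \ref{thm:main} and Proposition \ref{prop:trivial} give the exact regularity threshold: the full shifts are superrigid for $\omega$-continuous cocycles if and only if $\sum_n\omega(n)<\infty$.
\end{example}

\begin{remark}
One end does suffice for sufficiently regular cocycles. By Proposition \ref{prop:trivial}(1), the full shifts of every one-ended group are superrigid for $r^n$-continuous cocycles whenever $r^{-1}>\lim_n|B(n)|^{1/n}$.
\end{remark}

\begin{remark}\label{rem:CJ}
Our results contain \cite[Theorem 1.1]{CJ2}. The hypotheses there on ends and divergence give $\Fw$ for every $\omega(n)=r^n$. The other hypotheses provide an element $a$ of infinite order such that $\rho(k)=\min_{|j|\ge k}|a^j|$ satisfies $\sum_k\lambda^{\rho(k)}<\infty$ for all $0<\lambda<1$. They also provide a homoclinic class $Y$ with $Y\cap a^{-1}Y$ dense, and integers $N(R)$ with the following property. If $x,y\in Y$ agree on $B(N(R))$, then some $z\in Y$ agrees with $x$ on $a^kB(\lfloor\rho(k)/4\rfloor+R)$ and with $y$ on $a^{-k}B(\lfloor\rho(k)/4\rfloor+R)$, for all $k\ge0$. Moreover $N(R)=O(R+1)$ if $a$ is undistorted.

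Homoclinic classes that meet are equal, so $aY=Y$. The rays through the positive and the negative powers of $a$ give
\[
\kappa(x,y)\le2|a|\sum_{k\ge0}r^{\lfloor\rho(k)/4\rfloor+R-|a|}=O(r^R).
\]
So $X$ has $\omega$-specification. If $a$ is undistorted, then $\varepsilon(n)$ decays exponentially, and the transfer map is H\"older by \eqref{eq:modb}. We have used only one element $a$, and we have not used the mixing assumption of \cite{CJ2}.
\end{remark}

We now turn to targets in Popa's class $\Ufin$.

\begin{example}\label{ex:surface}
Let $G$ be the fundamental group of a closed orientable surface of genus at least $2$, acting on the Poincar\'e disc. We show that for $|A|\geq2$ there is a H\"older cocycle on $A^G$, with target in $\Ufin$, that is not measurably cohomologous to a homomorphism.

Put $u(g)=\operatorname{Re}g(0)$. The orbit of $0$ accumulates on the whole circle, so $u$ has no limit. Choose disjoint hyperbolic discs $D_g$ of equal radius about the points $g(0)$. For $s\in S$ we have $|u(gs)-u(g)|=O(1-|g(0)|)$, and the Euclidean area of $D_g$ is comparable to $(1-|g(0)|)^2$. The orbit map is a quasi-isometry, so the discs $D_g$ with $|g|\ge n$ lie in a boundary annulus of area $O(e^{-\alpha n})$ for some $\alpha>0$. Hence
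\[
\sum_{|h|\ge n}|\eta(s)(h)|^2=O(e^{-\alpha n}).
\]
Thus the cocycle $c_u$ of Lemma \ref{lem:example} is H\"older with values in $\ell^2(G)\rtimes G$.

This target lies in $\Ufin$ by the usual Gaussian construction. Give $\R^G$ the product of standard Gaussian measures, and for $v\in\ell^2(G)$ let $W(v)=\exp(i\langle v,\cdot\rangle)$. Then $(v,g)\mapsto W(v)\lambda_g$ is a homomorphism into the unitary group of $L^\infty(\R^G)\rtimes G$, where the $\lambda_g$ are the canonical unitaries. Elements with different $g$ have orthogonal images, and $\|W(v)-W(w)\|_2^2=2-2\exp(-\|v-w\|^2/2)$. So this is a topological embedding with closed image.
\end{example}

In the other direction, measurable superrigidity implies H\"older superrigidity, by the following regularity result in the style of Liv\v sic \cite{Liv}.

\begin{proposition}\label{prop:livsic}
Let $G$ be any finitely generated infinite group, $\omega$ a summable modulus and $c:G\times A^G\to H$ an $\omega$-continuous cocycle with $H\in\Ginv$. If \eqref{eq:cob} holds almost everywhere with $b$ measurable, then $b$ agrees almost everywhere with an $\tw$-continuous map, for which \eqref{eq:cob} holds everywhere.
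\end{proposition}
\begin{proof}
Let $U_n$ be the open subgroup of those $\tau\in A^G$ that vanish at all $h$ with $|h|<n$. Suppose that $\tau\in U_n$ has finite support contained in $G^+$ or in $G^-$. Summing \eqref{eq:step} along the corresponding ray of Lemma \ref{lem:halves}, and using Lemma \ref{lem:conv}(2), we get $d(b(x),b(x+\tau))\le2C\tw(n)$ for almost every $x$. So the bound $4C\tw(n)$ holds almost everywhere for each finitely supported $\tau\in U_n$. By continuity in measure, it does so for each $\tau\in U_n$. By Fubini's theorem, the essential range $R_n(x)$ of $b$ on the coset $x+U_n$ has diameter at most $4C\tw(n)$. These closed non-empty sets decrease with $n$, so they meet in a single point $b'(x)$. The map $b'$ is $\tw$-continuous and equals $b$ almost everywhere. Since the measure has full support, \eqref{eq:cob} holds everywhere for $b'$.
\end{proof}

\begin{remark}
Let $G$ be an infinite hyperbolic group with property (T). By Popa's theorem and Proposition \ref{prop:livsic}, its full shifts are H\"older superrigid for all targets in $\Ufin$. By Theorem \ref{thm:main}(2) and (R1), some H\"older cocycle with target $c_0(G)\rtimes G$ is not even measurably cohomologous to a homomorphism. So Popa's theorem does not extend from $\Ufin$ to $\Ginv$, and restricting the targets changes the class of superrigid groups.
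\end{remark}

Our non-trivial cocycles have infinite-dimensional targets, and we leave the following open.

\begin{question}
Let $G$ be a finitely generated one-ended group. Is every H\"older cocycle over a full shift of $G$ with values in $\R$, or in a compact Lie group, H\"older cohomologous to a homomorphism?
\end{question}

\begin{thebibliography}{99}
\bibitem{Bow} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem{CJ1} N.-P. Chung and Y. Jiang, \emph{Continuous cocycle superrigidity for shifts and groups with one end}, Math. Ann. \textbf{368} (2017), 1109--1132.

\bibitem{CJ2} N.-P. Chung and Y. Jiang, \emph{Divergence, undistortion and H\"older continuous cocycle superrigidity for full shifts}, Ergodic Theory Dynam. Systems \textbf{41} (2021); numbering as in arXiv:1709.10218.

\bibitem{Cohen} D. B. Cohen, \emph{Continuous cocycle superrigidity for the full shift over a finitely generated torsion group}, arXiv:1706.03743.

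\bibitem{DM} S. Das and M. Mj, \emph{Controlled Floyd separation and non relatively hyperbolic groups}, arXiv:1408.0879.

\bibitem{Dun} M. J. Dunwoody, \emph{An inaccessible group}, Geometric group theory, Vol. 1 (Sussex, 1991), London Math. Soc. Lecture Note Ser. 181, Cambridge Univ. Press, 1993, 75--78.

\bibitem{Floyd} W. J. Floyd, \emph{Group completions and limit sets of Kleinian groups}, Invent. Math. \textbf{57} (1980), 205--218.

\bibitem{Furman} A. Furman, \emph{On Popa's cocycle superrigidity theorem}, Int. Math. Res. Not. IMRN (2007), Art. ID rnm073.

\bibitem{Ger} V. Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. \textbf{22} (2012), 1361--1399.

\bibitem{HNN} G. Higman, B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{24} (1949), 247--254.

\bibitem{Hru} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010), 1807--1856.

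\bibitem{Kar} A. Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra \textbf{31} (2003), 5361--5376.

\bibitem{KS} A. Katok and R. J. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{79} (1994), 131--156.

\bibitem{Lev} I. Levcovitz, \emph{Thick groups have trivial Floyd boundary}, Proc. Amer. Math. Soc. \textbf{148} (2020), 513--521; numbering as in arXiv:1811.12694.

\bibitem{Liv} A. N. Liv\v sic, \emph{Cohomology of dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 1296--1320.

\bibitem{OOS} A. Yu. Olshanskii, D. V. Osin and M. V. Sapir, \emph{Lacunary hyperbolic groups}, with an appendix by M. Kapovich and B. Kleiner, Geom. Topol. \textbf{13} (2009), 2051--2140.

\bibitem{Osin} D. V. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. \textbf{16} (2006), 99--118.

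\bibitem{PS} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 249--272.

\bibitem{Popa} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007), 243--295.

\bibitem{Schmidt} K. Schmidt, \emph{The cohomology of higher-dimensional shifts of finite type}, Pacific J. Math. \textbf{170} (1995), 237--269.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer-Verlag, Berlin--New York, 1980.
\end{thebibliography}
\end{document}
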